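# An explicit index formula for maximally hypoelliptic operators and for families with cylindrical ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a closed differential form Φ to any family of operators with local parametrices on the fibres of a vector bundle. It is a finite sum of integrals of Schwartz kernels, with rational coefficients. We prove that the index of every ∗-maximally hypoelliptic differential operator on a closed manifold is the integral of Φ, evaluated on the principal part, over a cycle of nilpotent homogeneous spaces. No regularity of the Hörmander structure is assumed. The same form computes the families index for Rockland pseudodifferential operators on all filtered manifolds, and for fully elliptic pseudodifferential operators on manifolds with cylindrical ends.

## 1. Introduction

Albin and Melrose [AM] stress that a K-theoretic index theorem is not yet a formula. When the symbol is noncommutative, the passage to $K(T^*M)$ goes through homotopies that are not explicit. They give formulae in terms of the model operators for the scattering, zero and transmission calculi, and leave the $b$-calculus to later work. The same problem arises for hypoelliptic operators, where it goes back to Epstein and Melrose.

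The best previous results known to me are these.

* **Hypoelliptic operators, K-theory.** There are index theorems for contact manifolds (van Erp; Baum–van Erp [BvE]), for filtered manifolds (see Goffeng–Kuzmin [GK] and Kasparov [Ka]), and for all ∗-maximally hypoelliptic differential operators (Mohsen [Mo1]). Mohsen's theorem requires inverting a Connes–Thom isomorphism. In [Mo3, §2.2] he also alludes to a formula involving Pontryagin classes; I have not seen its statement.
* **Hypoelliptic operators, local formulae.** These are known for contact manifolds (Gorokhovsky–van Erp [GvE1, GvE2]) and for foliations, where the symbols commute (Perrot–Rodsphon [PR]).
* **Cylindrical ends.** There are families formulae for Dirac operators (Bismut–Cheeger; Melrose–Piazza). For pseudodifferential operators there are a K-theoretic families theorem [MR1], eta forms for the boundary family [MR2], and numerical formulae involving the full symbol (Melrose–Nistor; Lauter–Moroianu [LM]).

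### 1.1 The form Φ

Let $V\to W$ be a Euclidean bundle of rank $n$ and $E=E^+\oplus E^-\to W$ a complex bundle, both with connections. Let $\mathbb B\subset V$ be a ball bundle. Let $\nabla$ be a connection on the bundle with fibres $C^\infty(\mathbb B_w,E_w)$, preserving the splitting. We require that locally $\nabla=d+\theta$, where $\theta$ is a one-form with values in differential operators. The default choice is the *linear* connection induced from $V$ and $E$.

Let $P_w$ (from $E^+$ to $E^-$) and $Q_w$ be smooth families of operators on $\mathbb B_w$ which, with their adjoints, preserve smoothness. Assume that their kernels are supported in $|v-v'|\le\varepsilon$, and that $S=1-QP$ and $S'=1-PQ$ have smooth kernels. As in [CM], form the idempotents
$$\Pi=\Pi(P,Q)=\begin{pmatrix}S^2&S(1+S)Q\\ PS&1-S'^2\end{pmatrix},\qquad \Pi_0=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$

Let $\psi_1,\dots,\psi_n$ be an orthonormal frame of $V$, regarded as odd variables that anticommute with one-forms. Put
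$$\mathbf v=\sum v^j\psi_j,\qquad D\Pi=\nabla\Pi+[\mathbf v,\Pi],\qquad \Theta=\nabla^2+[\nabla,\mathbf v].$$
Here $\nabla^2$ is the curvature, and in $[\nabla,\mathbf v]$ the $\psi_j$ are differentiated by the connection on $V$. For the linear connection, $[\nabla,\mathbf v]=0$. Define
$$\langle b_0,\dots,b_l\rangle=\int_{\Delta^l}\!ds\int \delta\Big(\sum_{j} s_jv_j\Big)\operatorname{tr} b_0(v_l,v_0)\,b_1(v_0,v_1)\cdots b_l(v_{l-1},v_l)\,dv_0\cdots dv_l ,\tag{1}$$
where the standard simplex $\Delta^l$ has volume $1/l!$. Let $\int^{\rm Ber}$ extract $\alpha$ from $\alpha\,\psi_n\cdots\psi_1$, and write $X^{\times i}$ for $i$ consecutive entries $X$. Then
$$\boxed{\ \Phi=\int^{\rm Ber}\sum_{k\ge0}\frac{(-1)^k(2k)!}{k!}\sum_{i_0,\dots,i_{2k}\ge0}\big\langle \Pi-\tfrac12,(-\Theta)^{\times i_0},D\Pi,(-\Theta)^{\times i_1},\dots,D\Pi,(-\Theta)^{\times i_{2k}}\big\rangle\ }\tag{2}$$
For $k=0$, the first entry is $\Pi-\Pi_0$.

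The sum is finite, and Φ is a form on $W$ with values in the orientation line $o(V)$. Only points with $|v_j|=O(\varepsilon)$ contribute. We always take $\varepsilon$ so small that the boundary of $\mathbb B$ plays no role.

For $n=0$ we write $\operatorname{ch}(\Pi)$ instead of Φ, and also allow $E$ to be a bundle of sections along the fibres of a fibration. This is the JLO form of the Chern character of $[\Pi]-[\Pi_0]$; see [Go]. Chern characters are normalized as $\operatorname{tr}e^{-\nabla^2}$.

### 1.2 Results

Let $M$ be a closed $n$-manifold with finitely many smooth vector fields satisfying Hörmander's condition, each given a positive integer weight. Choose $N$, at least as large as every weight, so that the brackets of weight $\le N$ span $TM$.

Let $\mathfrak g$ be the free Lie algebra on these generators, truncated above weight $N$. Let $G$ be its group and $\delta_\lambda$ its dilations. A homogeneous orthonormal basis $e_j$, of weights $d_j$, corresponds to vector fields $Y_j$. For a word $\alpha$, let $d(\alpha)$ be its total weight. Consider
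$$P=\sum_{d(\alpha)\le m}a_\alpha Y^\alpha:\ C^\infty(M,E^+)\to C^\infty(M,E^-),\qquad m\ge1,$$
where the $Y_j$ act through a connection. The operator is *∗-maximally hypoelliptic* if it is Fredholm $H^{s+m}_Y\to H^s_Y$ on the adapted Sobolev spaces, for all $s$. By [AMY] this is equivalent to the Helffer–Nourrigat condition for $P$ and $P^*$.

Let $\mathrm{Gr}$ be the Grassmannian of $n$-planes in $\mathfrak g$, with tautological bundle $V$. For $0<t\le1$ put
$$Y_t(u)=\sum u_jt^{d_j}Y_j,\qquad \mathfrak h_{x,t}=\{u:Y_t(u)(x)=0\},\qquad \Gamma_t=\{(x,\mathfrak h_{x,t}^\perp)\}\subset M\times\mathrm{Gr}.$$
On $\Gamma_t$ we have $V\cong TM$, so $\Gamma_t$ is an $n$-cycle with coefficients in $o(V)$. Its limit set $\mathcal T$ as $t\to0$ is the set of *tangent cones* [Mo2]. It lies in
$$\mathcal A=\{(x,V):\ \mathfrak h=V^\perp\text{ is a subalgebra}\}.$$
For $w=(x,V)\in\mathcal A$, the principal part $\sum_{d(\alpha)=m}a_\alpha(x)e^\alpha$ acts on $H\backslash G$, where $H=\exp\mathfrak h$. The *model operator* $P_w$ is this operator in the chart $V\ni v\mapsto H\exp v$.

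For smooth vector fields $\mathcal T$ can be wild, so we thicken it slightly. Give $M$ an analytic structure, and let $G\rtimes\mathbb R_+$ act on $V^\perp$ by conjugation and dilation. For a compact subanalytic neighbourhood $\mathcal N$ of $\mathcal T$, put
$$\mathcal T_{\mathcal N}=\{w\in\mathcal A:\text{ the orbit of }w\text{ lies in }\mathcal N\}.$$
This set contains $\mathcal T$ (§4.1). It is compact and subanalytic, hence a neighbourhood retract. Retracting $\Gamma_t$, for small $t$, gives a class in $H_n(\mathcal T_{\mathcal N};o(V))$. Let $C$ be any subanalytic cycle in this class.

**Theorem A.** *Let $P$ be ∗-maximally hypoelliptic. If $\mathcal N$ is small enough, the model operators $P_w$, $w\in\mathcal T_{\mathcal N}$, have the smoothly varying local parametrices $Q_w$ of (9) below, and*
$$\operatorname{ind}P=\int_C\Phi(P_w,Q_w).$$
*If the vector fields are real-analytic, or the filtration has constant ranks, one may take $C=\lim_{t\to0}\Gamma_t$. This cycle is supported on $\mathcal T$ itself.*

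In the analytic case $C=[M_{\rm reg}]+C_{\rm sing}$. Here $M_{\rm reg}$ is the open set where the ranks are locally constant, and $C_{\rm sing}$ lies over its complement. The integral over $C_{\rm sing}$ is the analogue of the eta term of [AM].

For constant ranks we can treat pseudodifferential families. Let $\pi:M\to B$ be a fibration of closed manifolds, with a Lie filtration of $T(M/B)$ by subbundles. Let $V=\operatorname{gr}T(M/B)$. Its fibres are the osculating groups, which need not be isomorphic to one another.

**Theorem B.** *Let $P$ be a family in the van Erp–Yuncken calculus [vEY] with invertible principal cosymbol. Let $\sigma$ and $\sigma'$ be the convolution operators on the fibres of $V$ given by the cosymbol and its inverse, cut off near the identity. Then*
$$\operatorname{Ch}(\operatorname{Ind}P)=\Big[\int_{M/B}\Phi(\sigma,\sigma')\Big].$$

Finally, let the fibres of $M\to B$ be compact $n$-manifolds with boundary, and attach an end $\partial M\times[0,\infty)_r$. Let $P$ be an elliptic family of classical pseudodifferential operators. Assume that, modulo smooth rapidly decreasing kernels, $P$ is given on the end by a translation-invariant operator in the suspended calculus of [Me]. Assume that its indicial family $I(\tau)$ is invertible for all real $\tau$. This is the product-type form of a fully elliptic $b$- or cusp family.

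**Theorem C.** *Let $\Pi_\sigma$ be the idempotent of the principal symbol, and orient $T^*(M/B)$ by $dx^1d\xi_1\cdots dx^nd\xi_n$. Then*
$$\operatorname{Ch}(\operatorname{Ind}P)=\Big[\Big(\frac i{2\pi}\Big)^n\int_{T^*(M/B)}\operatorname{Td}\wedge\operatorname{ch}(\Pi_\sigma)+\eta^{\rm loc}(I)+\eta^{\rm glob}(I)\Big].$$
*The last two terms are the convergent integrals (4) below. They involve only the indicial family and choices made on the end.*

As in any Chern–Weil formula, the forms depend on connections and cutoffs, while the resulting classes do not. Edge and general fibred-cusp operators are not treated here.

The construction combines the JLO character, the Mathai–Quillen Berezin integral, the localization of Connes–Moscovici [CM], and Kasparov's idea of viewing an operator as a family on the tangent spaces. Perrot [Pe] also obtains the Todd class from a JLO formula. The charts in §4 are those of Nagel–Stein–Wainger, parametrized as in [Mo2].

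## 2. Three properties of Φ

**Lemma 1.** *The form Φ is smooth and closed. It is natural under pull-back, so its class is invariant under smooth homotopies of $\Pi$ and $\nabla$.*

*Proof.* Introduce a variable $p\in V^*$ and consider words
$$a=p^\beta\, b_0e^{-is_0p\cdot v}\cdots b_le^{-is_lp\cdot v}.$$
Each letter $b_j$ is a differential operator or a smooth kernel of small propagation, with coefficients in $\Omega(W)\otimes\Lambda V$. Suppose that $\sum s_j=1$ and that some letter is smoothing. Put
$$T(a)=(2\pi)^{-n}\int dp\int^{\rm Ber}\operatorname{Tr}(\chi a),$$
where $\chi\in C_c^\infty(\mathbb B)$ equals $1$ on $\frac12\mathbb B$.

Differential letters can be absorbed into smoothing ones, at the cost of polynomials in $p$. Since $\sum s_j=1$, translating all the kernel variables together shows that $\operatorname{Tr}(\chi a)$ is the Fourier transform of a test function. So it is Schwartz in $p$. Fourier inversion gives the inner integral in (1), with $\delta$ replaced by $(i\partial)^\beta\delta$. Hence $T(a)$ is smooth in $w$ and independent of $\chi$, and $T$ vanishes on graded commutators.

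Put $F=\Theta+ip\cdot v$, and define $e^{-sF}$ by its finite Duhamel expansion. Then (2) reads
$$\Phi=\sum_k\frac{(-1)^k(2k)!}{k!}\int_{\Delta^{2k}}T\big((\Pi-\tfrac12)e^{-s_0F}D\Pi\,e^{-s_1F}\cdots D\Pi\,e^{-s_{2k}F}\big)\,ds,\tag{3}$$
with the same convention for $k=0$.

Changing the connection that acts on the $\psi_j$ changes $\Theta$ by $\sum\nu_jv^j$, with $\nu_j$ even and nilpotent. This is a nilpotent translation of $p$, so it does not change Φ. We may therefore work locally with $\nabla\psi_j=0$. Set
$$D=d+i\sum p_j\,\partial/\partial\psi_j+[\theta+\mathbf v,\ \cdot\ ].$$
This agrees with the earlier definition of $D\Pi$. We have $D^2=[F,\cdot]$, $DF=0$, $D\Pi_0=0$ and $TD=dT$.

We now use Quillen's transgression argument. Adjoin an odd variable $\vartheta$ with $\vartheta^2=1$, and put $T'(a+\vartheta b)=T(b)$. This is a graded trace with $T'D=-dT'$. Let
$$\gamma=\vartheta(2\Pi-1),\qquad\gamma_0=\vartheta(2\Pi_0-1),\qquad D_\lambda=D+\lambda[\gamma,\cdot],\qquad K=F+\lambda D\gamma+\lambda^2 .$$
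Since $\gamma^2=1$, we have $D_\lambda K=0$ and $D_\lambda\gamma=D\gamma+2\lambda$. Put
$$\omega=\gamma e^{-K}-\gamma_0e^{-F-\lambda^2},\qquad R=e^{-K}-e^{-F-\lambda^2}.$$
Both are integrals of words containing a smoothing letter. Expanding in $\lambda D\gamma$, and using $\pi^{-1/2}\int_0^\infty\lambda^{2k}e^{-\lambda^2}d\lambda=(2k)!/(2\cdot4^kk!)$, gives
$$\Phi=\pi^{-1/2}\int_0^\infty T'(\omega)\,d\lambda .$$
On the other hand,
$$D\omega=(D\gamma)e^{-K}+\lambda\big(e^{-K}-\gamma e^{-K}\gamma\big).$$
The element $e^{-F}-\gamma e^{-F}\gamma$ contains no $\vartheta$, and $T'(\gamma R\gamma)=-T'(R)$. Therefore
$$T'(D\omega)=T'\big((D\gamma)e^{-K}\big)+2\lambda T'(R)=-\partial_\lambda T'(R).$$
As $T'(R)$ vanishes at $\lambda=0$ and $\lambda=\infty$, we get $d\Phi=0$. ∎

The same argument confirms the standard fact that $\operatorname{ch}\Pi(P,Q)$ represents $\operatorname{Ch}(\operatorname{Ind}P)$ for a Fredholm family. Perturb $P$ by a smoothing family so that its kernel has constant rank, and deform $Q$ to the generalized inverse. Change the connection by finite-rank operators so that it preserves $S$ and $S'$. The form becomes $\operatorname{Tr}Se^{-\nabla^2}-\operatorname{Tr}S'e^{-\nabla^2}$.

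Now let $\pi:M\to B$ be a fibration, and let $\Pi$ be a family of such idempotents on its fibres, supported close to the diagonal. Fix a connection $\nabla^H$ on the bundle of fibrewise sections, given by a horizontal distribution and a connection on $E$.

Let $\kappa_x:\mathbb B_x\to M_{\pi(x)}$ be a smooth family of charts with $\kappa_x(0)=x$, and identify $o(V)$ with $o(T(M/B))$ through $d\kappa$. Then $\kappa_x^*\Pi$ is a family over $W=M$. Define the *resting connection* to be $d_x+\nabla^H$, where $d_x$ differentiates along the fibre with the point $y=\kappa_x(v)$ held fixed.

**Proposition 2.** *For the resting connection, $\int_{M/B}\Phi(\kappa^*\Pi)=\operatorname{ch}(\Pi)$ when the fibres are closed.*

*More generally, let $f\in C_c^\infty(M)$. Then $\int_{M/B}f\Phi$ is obtained from $\operatorname{ch}(\Pi)$ by inserting the weight $f(x_s)$ in each kernel integral. Here $x_s$ is the solution $x$ of $\sum s_j\kappa_x^{-1}(y_j)=0$.*

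*Proof.* Write $v=X(x,y)=\kappa_x^{-1}(y)$ and use $y$ as the kernel variable. In a local frame,
$$F=\Big(ip\cdot X+\sum_j d_xX^j\,\psi_j\Big)+(\nabla^H)^2+[\nabla^H,\mathbf v],\qquad D\Pi=\nabla^H\Pi+[\mathbf v,\Pi].$$
The term in parentheses is a multiplication operator. Expand (3) about it.

Fibre integration needs $n$ differentials $dx$, and these occur only in that term. Each comes with a $\psi_j$, so all other terms containing a $\psi_j$ drop out. What remains is the expansion of $\operatorname{ch}(\Pi)$, with each kernel integral weighted by
$$\delta(X_s)\det(-\partial_xX_s)\,dx,\qquad X_s=\sum s_jX(x,y_j).$$
The $y_j$ are close together, and $-\partial_xX=(d\kappa)^{-1}$ on the diagonal. By the inverse function theorem, the weight is the unit point mass at $x_s$. ∎

**Proposition 3.** *Suppose that $\nabla$ is linear and that $\Pi$ is translation invariant, with symbol $\Pi(w,\xi)$. Let $R$ be the curvature of $V$. Then*
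$$\Phi=\Big(\frac i{2\pi}\Big)^n\operatorname{Td}\wedge\int_{V^*/W}\operatorname{ch}\Pi(w,\xi),\qquad \operatorname{Td}=\det\frac R{e^R-1}.$$
*The fibre integral takes the coefficient of $d\xi_n\cdots d\xi_1$, placed on the right.*

*Proof.* Here $F=F_0+R^E$, where $F_0=ip\cdot v-(Rv)\cdot\partial_v$ and $R^E$ is the curvature of $E$. Expand (3) about $F_0$. All letters are then Fourier multipliers, and
$$e^{-sF_0}e^{iv\cdot\xi}=e^{iv\cdot\xi(s)},\qquad \dot\xi=R^{\mathsf T}\xi-p,\qquad\xi(0)=\xi.$$
So a word maps $e^{iv\cdot\xi}$ to $b(\xi,p)e^{iv\cdot\xi(1)}$, where $b$ is the product of the letters evaluated along the path.

Change variables from $p$ to
$$\zeta=\xi(1)-\xi=\frac{e^{R^{\mathsf T}}-1}{R^{\mathsf T}}(R^{\mathsf T}\xi-p).$$
This contributes the Jacobian factor $\operatorname{Td}$. As $\chi\to1$, the $v$-integral gives $(2\pi)^n\delta(\zeta)$. When $\zeta=0$ the path is constant, so all letters are evaluated at $\xi$.

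Finally, $D\Pi=\nabla\Pi+i\sum\psi_j\partial_{\xi_j}\Pi$. This is the covariant differential on the total space of $V^*$, with the vertical coframe replaced by $i\psi_j$. ∎

## 3. Proofs of Theorems B and C

### 3.1 Theorem B

We use the following facts from [vEY], which also treats the fibrewise calculus.

* An operator $P$ extends to an essentially homogeneous distribution $\mathbb P$ on the filtered tangent groupoid. It is smooth off the units, equals $P$ at $t=1$, and represents the cosymbol at $t=0$.
* If the cosymbol is invertible, $P$ has a parametrix $Q$ in the calculus. Let $\mathbb Q$ be its extension.
* An extension with zero cosymbol is a smooth kernel plus $t$ times an extension of order one less. Extensions of sufficiently negative order are $C^k$.

Iterating the last fact shows that $1-\mathbb Q\mathbb P$ and $1-\mathbb P\mathbb Q$ are smooth. Cut $\mathbb P$ and $\mathbb Q$ off near the units. This changes them by smooth kernels and preserves the index.

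In exponential coordinates, $\Pi(\mathbb P,\mathbb Q)$ is a family as in §1.1 over $M\times[0,1]$. It equals $\Pi(\sigma,\sigma')$ at $t=0$ and $\kappa^*\Pi(P,Q)$ at $t=1$. Interpolate affinely between the linear connection at $t=0$ and the resting connection at $t=1$. Lemma 1 and Proposition 2 give the theorem. ∎

For the trivial filtration, Proposition 3 turns this into the Atiyah–Singer families formula, which has not been used.

### 3.2 Theorem C

Use metrics and connections of product type on the end. By [Me], $I(\tau)^{-1}$ lies in the suspended calculus. So $P$ has a parametrix $Q$ with indicial family $I^{-1}$ and with smooth, rapidly decreasing remainders.

Choose $P^0,Q^0$ that differ from $P,Q$ by smoothing operators, are supported near the diagonal, and are translation invariant on the end. Let $I^0,J^0$ be their indicial families. We use two paths.

The *local path* is the path of §3.1 for $(P^0,Q^0)$, with all choices translation invariant on the end. It runs from $\Pi_\sigma$ with the linear connection to $\kappa^*\Pi(P^0,Q^0)$ with the resting connection. Call its form $\Phi^{\rm loc}$.

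The *global path* is $\Pi^s=\Pi\big((1-s)P^0+sP,\ (1-s)Q^0+sQ\big)$. Its indicial family is
$$\Pi^s(\tau)=\Pi\big((1-s)I^0(\tau)+sI(\tau),\ (1-s)J^0(\tau)+sI(\tau)^{-1}\big).$$
The difference $\Pi^s(\tau)-\Pi_0$ is smoothing on the boundary fibres and Schwartz in $\tau$. With $s$ the parameter of either path, define
$$\eta^{\rm loc}=\int_0^1\!ds\int_{\partial M/B}\iota_{\partial_s}\Phi^{\rm loc},\qquad \eta^{\rm glob}=\frac i{2\pi}\int_0^1\!ds\ \iota_{\partial_s}\!\int_{\mathbb R_\tau}\operatorname{ch}\Pi^s(\tau).\tag{4}$$
The first is evaluated on the end, with the outward-normal-first orientation.

Extend $r$ smoothly to the interior. Let $f(r)=f_0(r-R)$, where $f_0=1$ on $(-\infty,0]$, $f_0=0$ on $[1,\infty)$, and $R$ is large. Let $\operatorname{ch}_f$ be $\operatorname{ch}$ with the weight $f(\sum s_jr(y_j))$ in each kernel integral. Write $\equiv$ for equality modulo exact forms on $B$.

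For a closed form $\Psi$ along a path, the homotopy formula gives
$$\int f\Psi|_{s=1}-\int f\Psi|_{s=0}\equiv\int_0^1ds\int(-f')\,dr\wedge\iota_{\partial_s}\Psi .\tag{5}$$

Apply (5) to $\Phi^{\rm loc}$. For product exponential charts, $r(x_s)=\sum s_jr(y_j)$ on the end. The form at $s=0$ has no $dr$-component there. So Propositions 2 and 3 give
$$\operatorname{ch}_f(\Pi^0)\equiv\Big(\frac i{2\pi}\Big)^n\int_{T^*(M/B)}\operatorname{Td}\wedge\operatorname{ch}(\Pi_\sigma)+\eta^{\rm loc}.$$

Next apply (2) to $\Pi^s$, with $n=1$ and $W=B\times\mathbb R_\rho\times[0,1]$. The kernel variables $y_j$ now range over the whole fibre, and $v=r(y)-\rho$. The kernels decrease rapidly off the diagonal and $r$ is proper, so the integrals converge as distributions in $\rho$. The functional $T$ is still a graded trace with $TD=dT$. Thus the proof of Lemma 1 gives a closed current $\Psi$, which vanishes for $\rho\ll0$.

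The calculation in Proposition 2 gives $\int f(\rho)\Psi|_s=\operatorname{ch}_f(\Pi^s)$. As $\rho\to\infty$, the part of $\Psi$ without $d\rho$ converges to the corresponding form for the translation-invariant operator. By the proof of Proposition 3, with operator-valued symbols and $V$ trivial, this form is $\frac i{2\pi}\int\operatorname{ch}\Pi^s(\tau)$. So (5) gives
$$\operatorname{ch}_f(\Pi^1)-\operatorname{ch}_f(\Pi^0)\equiv\eta^{\rm glob}+o(1)\qquad(R\to\infty).$$

Finally, $\Pi^1-\Pi_0$ has a rapidly decreasing kernel, so $\operatorname{ch}_f(\Pi^1)\to\operatorname{ch}(\Pi^1)$. The exact forms are a closed subspace, and the theorem follows. ∎

## 4. Proof of Theorem A

In the singular case there is no smooth tangent groupoid. Instead we construct parametrices that are smooth, in Whitney's sense, on a closed subset of $\mathcal W=M\times\mathrm{Gr}\times\mathbb R_t$. Put $\Gamma=\bigcup_{0<t\le1}\Gamma_t\times\{t\}$, and place $\mathcal A$ at $t=0$.

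### 4.1 Charts

Brackets of weight $\le N$ are those of $\mathfrak g$, and longer ones are smooth combinations of the $Y_j$. Hence
$$[Y_t(v),Y_t(u)](y)=Y_t\big(c_{y,t}(v)u\big)(y),\qquad c_{y,t}(v)=\operatorname{ad}_v+O(t|v|),$$
with $c$ smooth. Let $\kappa(v)=\exp(Y_t(v))x$. Solve $\dot J_s=-c_{\kappa(sv),t}(v)J_s$ with $J_0=1$, and put
$$J=J_1,\qquad A=\int_0^1J_1J_s^{-1}ds.$$
Differentiating along the flow shows that the time-$s$ flow carries $Y_t(u)(x)$ to $Y_t(J_su)(\kappa(sv))$. Therefore
$$d\kappa(v)u=Y_t(Au)(\kappa(v)),\qquad \mathfrak h_{\kappa(v),t}=J\,\mathfrak h_{x,t}.\tag{6}$$

For $w=(x,V,t)$, let $\pi_V$ be the orthogonal projection onto $V$. On a small ball $\mathbb B\subset V$, of radius $r$ independent of $w$ for bounded $t$, define
$$Z_j(v)=\pi_V\big(A\pi_V+J(1-\pi_V)\big)^{-1}e_j .$$
These vector fields span, and they are smooth in $w\in\mathcal W$.

On $\Gamma$, (6) shows that $\kappa|_{\mathbb B}$ is a local diffeomorphism and that $Z_j=\kappa^*(t^{d_j}Y_j)$. At $t=0$ we have $J=e^{-\operatorname{ad}v}$ and $A=(1-e^{-\operatorname{ad}v})/\operatorname{ad}v$. So on $\mathcal A$ the $Z_j$ give the action of $\mathfrak g$ on $H\backslash G$ in the chart $H\exp v$.

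On $\Gamma$, the map $\kappa|_{\mathbb B}$ is injective if $r$ is small. Indeed, any $v,v'\in\mathbb B$ are joined by the time-one flow of some $\sum u_jZ_j$ with $|u|\le Cr$. If $\kappa(v)=\kappa(v')$, the image curve $y(s)$ is a small periodic orbit of $Y_t(u)$. In coordinates $\int_0^1\dot y=0$, so
$$\sup|\dot y|\le\sup|\ddot y|\le Cr\sup|\dot y|.$$
Thus $y$ is constant and $v=v'$. On $\mathcal A$, injectivity follows from the inverse function theorem for $(h,v)\mapsto\exp h\exp v$.

Trivialize $\kappa^*E$ radially, let the $Z_j$ act through the pulled-back connection, and put
$$P_w=\sum t^{m-d(\alpha)}(\kappa^*a_\alpha)Z^\alpha .$$
This family is smooth on $\mathcal W$. It equals $\kappa^*(t^mP)$ on $\Gamma$, and it is the model operator on $\mathcal A$.

**Lemma 4.** *The set $\mathcal T$ is an invariant subset of $\mathcal A$. For each $\mathcal N$ there is $b>0$ such that, for small $t$, the set $\Gamma_t$ lies within distance $t^b$ of $\mathcal T_{\mathcal N}$. Moreover $\operatorname{vol}\Gamma_t=O(t^{-nN})$.*

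*Proof.* We have $\mathfrak h_{x,\lambda t}=\delta_\lambda^{-1}\mathfrak h_{x,t}$, which gives the volume bound.

If $v\in\mathfrak h_{x,t}$ then $\kappa(v)=x$. Differentiating (6) then shows that $c_{x,t}(v)$ preserves $\mathfrak h_{x,t}$. So the norm $\beta(V)$ of $\pi_V[\cdot,\cdot]$ on $V^\perp$ is $O(t)$ on $\Gamma_t$. This proves $\mathcal T\subset\mathcal A$.

Since $e^{s\operatorname{ad}v}$ grows polynomially, Gronwall's inequality gives $J=e^{-\operatorname{ad}v}+O(t(1+|v|)^C)$ whenever the error is at most $1$. Fix a small $a>0$, and let $g=(\exp v,\lambda)$ with $|v|,\lambda^{\pm1}\le t^{-a}$. By (6), $g\Gamma_t$ is within $o(1)$ of some $\Gamma_{t'}$ with $t'\le t^{1-a}$, uniformly in $g$. Hence it is within $o(1)$ of $\mathcal T$. In particular $\mathcal T$ is invariant.

It also follows that $\Gamma_t\subset\mathcal A_{t^a}$ for small $t$, where
$$\mathcal A_s=\{w:\ \beta\le s,\text{ and } gw\in\mathcal N\text{ whenever }|v|,\lambda^{\pm1}\le1/s\}.$$
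These compact sets form a globally subanalytic family decreasing to $\mathcal T_{\mathcal N}$. The function $s\mapsto\sup_{\mathcal A_s}\operatorname{dist}(\cdot,\mathcal T_{\mathcal N})$ is subanalytic and tends to zero. It is therefore bounded by a positive power of $s$ [DM]. ∎

### 4.2 Uniform estimates

Put $l=2\,N!$ and $\mu=lm$. Taking adjoints with respect to Lebesgue measure, set
$$\mathsf D_w=\begin{pmatrix}0&P_w^*\\P_w&0\end{pmatrix},\qquad L_w=\mathsf D_w^{\,l},\qquad |u|_j=\sum_{d(\alpha)\le j}\|Z^\alpha u\|_{L^2}.$$

**Lemma 5.** *For small $\mathcal N$, the following hold uniformly for $w$ in the compact set $\mathcal K=\Gamma\cup\mathcal T_{\mathcal N}$ and $u\in C_c^\infty(\mathbb B)$:*
$$|u|_\mu\le C(\|L_wu\|+\|u\|),\qquad |u|_{\mu-1}\le C|u|_\mu^{1-1/\mu}\|u\|^{1/\mu}.\tag{7}$$

*Proof.* **On Γ.** By [AMY], the $H^s_Y$ form an interpolation scale with $H^0_Y=L^2$, and $Y^\alpha$ has order $d(\alpha)$ on it. Let $L$ be formed from $P$ on $M$ as above. It is Fredholm $H_Y^\mu\to L^2$, so
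$$\|Y^\alpha u\|\le C(\|Lu\|+\|u\|)^{d(\alpha)/\mu}\|u\|^{1-d(\alpha)/\mu},\qquad d(\alpha)\le\mu .$$
Multiply by $t^{d(\alpha)}$ and pull back by $\kappa$. The Jacobian $\mathcal J$ of $\kappa$ satisfies
$$Z_j\log\mathcal J=t^{d_j}\kappa^*\operatorname{div}Y_j-\operatorname{div}Z_j .$$
So $\log(\mathcal J/\mathcal J(0))$ is bounded in $C^\infty$, and the second inequality follows. Also $\kappa^*(t^\mu L)-L_w$ has weighted order $<\mu$ and bounded coefficients. The second inequality absorbs it and gives the first. By continuity, (7) holds on $\mathcal T$ as well.

**On $\mathcal T_{\mathcal N}$.** Let $\Delta=\sum(-1)^{\mu/2d_j}e_j^{\mu/d_j}$, a positive Rockland operator on $G$. Let $L_x$ be the principal part of $L$ at $x$, as an element of the enveloping algebra. For $w\in\mathcal A$, let $\pi_w$ be the representation on $L^2(H\backslash G)$. We use three known facts.

1. In every unitary representation, $\|\pi(e^\alpha)u\|\le C\|\pi(\Delta)^{d(\alpha)/\mu}u\|$. This is the Helffer–Nourrigat estimate; see [FF].
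2. The regular $0$-homogeneous symbols on $G$, which include $L_x\Delta^{-1}$, generate a $C^*$-algebra with spectrum $(\widehat G\setminus\{1\})/\mathbb R_+$ [FF].
3. Kirillov's map $\mathfrak g^*/G\to\widehat G$ is a homeomorphism [Br], and the support of $\pi_w$ is the closure of the image of the annihilator $V$ of $\mathfrak h$.

Fact 1 gives the second inequality of (7) on all of $\mathcal A$, and globally on $H\backslash G$.

Let $w\in\mathcal T$. The charts centred at other points of $H\backslash G$ are those of conjugates of $w$, which lie in $\mathcal T$. They give $H\backslash G$ bounded geometry. Summing (7) over a uniform partition of unity yields
$$\|\pi_w(\Delta)u\|\le C(\|\pi_w(L_x)u\|+\|u\|).$$
Dilation invariance of $\mathcal T$ removes the last term. Thus the symbol $a=L_x\Delta^{-1}$ satisfies $a^*a\ge c>0$ in all these representations.

Choose $\mathcal N_k\downarrow\mathcal T$. Let $\Sigma_k$ be the image in $M\times(\widehat G\setminus\{1\})/\mathbb R_+$ of the sets $\{x\}\times(V\setminus0)$, for $(x,V)\in\mathcal T_{\mathcal N_k}$. By Fact 3, the $\Sigma_k$ are closed and decrease to the corresponding set for $\mathcal T$. On that set $(c-a^*a)_+=0$.

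In the spectrum of a $C^*$-algebra, the set where a given element has norm $\ge c/2$ is quasi-compact. For the element $(c-a^*a)_+$, this set therefore misses some $\Sigma_k$. Then $\pi_w(a^*a)\ge c/2$ for all $w\in\mathcal T_{\mathcal N_k}$. Fact 1 now gives the first inequality, after absorbing the change of density as before. ∎

### 4.3 Parametrices

Shrink the radius $r$. By (7) and Poincaré's inequality, we may assume $\|u\|\le C\|L_wu\|$ on $C_c^\infty(\mathbb B)$.

Choose a smooth radial potential $U\ge0$ that vanishes on $\frac12\mathbb B$ and equals $(r-|v|)^{-8\mu^2}$ near the boundary. Put
$$\mathcal H_w=L_w^2+U.$$
Let $\mathcal S$ be the space of smooth sections on $\overline{\mathbb B}$ that vanish to infinite order at the boundary.

Call an operator $X$ *pseudolocal* if $X$ and $X^*$ are continuous on $\mathcal S$, and if $(1-\zeta')X\zeta$ and $(1-\zeta')X^*\zeta$ have kernels in $\mathcal S\hat\otimes\mathcal S$. Here $\zeta,\zeta'\in C_c^\infty(\mathbb B)$ are arbitrary with $\zeta'=1$ near $\operatorname{supp}\zeta$. Inserting an intermediate cutoff shows that these operators form an algebra, in which products of bounded sets are bounded.

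**Lemma 6.** *For $w\in\mathcal K$, the operator $\mathcal H_w$ is invertible on $\mathcal S$. The inverses $\mathcal G_w$ form a bounded set of pseudolocal operators.*

*Proof.* All constants below are uniform in $w$.

**Interior regularity.** We use Kohn's commutator method. Suppose $Lu+bu=f$ on an open set, with $b$ and $f$ smooth. Consider semiclassical operators $\mathsf A=a_h(v,hD)$, with symbols bounded in $C_c^\infty$ and supported over this set away from $\xi=0$.

Modulo $O(h^\infty)$, this class is stable under commutators with the $Z_j$, and under composition with smooth functions and with $h\partial_i$. A commutator with a function gains a factor $h$. Hence, with further operators in the same class,
$$L\mathsf A=\mathsf AL+\sum_{d(\alpha)<\mu}Z^\alpha\mathsf A_\alpha,\qquad \mathsf A=\sum_ih\partial_i\mathsf A_i .$$

Suppose $|\mathsf Au|_{\mu-1}=O(h^s)$ for every $\mathsf A$. This holds for some $s$, for any distribution $u$. The first identity and (7) give $|\mathsf Au|_\mu=O(h^s)$. Since the $Z_j$ span and $d_j\le\mu$, the second identity gives $\|\mathsf Au\|=O(h^{s+1})$. Then (7) gives
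$$|\mathsf Au|_{\mu-1}=O(h^{s+1/\mu}).$$
By iteration, $u$ is smooth. Reaching a given Sobolev order takes finitely many steps, and uses finitely many derivatives of $b$ and of the cutoffs.

The equation $\mathcal Hu=f$ is a system of this kind for the pair $(u,Lu)$. Let $\Omega'$ contain the $\eta$-neighbourhood of $\Omega$ and have distance at least $\eta$ from $\partial\mathbb B$. We obtain
$$\|u\|_{H^k(\Omega)}\le C_k\eta^{-C_k}\big(\|\mathcal Hu\|_{H^{C_k}(\Omega')}+\|u\|_{L^2(\Omega')}\big).\tag{8}$$

**Decay at the boundary.** For $f\in\mathcal S$, Lax–Milgram gives a solution of $\mathcal Hu=f$ with $\|u\|\le C\|f\|$. It is smooth in $\mathbb B$.

Let $\phi(s)$ be $|u|_\mu+\|U^{1/2}u\|$, computed on the $s$-neighbourhood of $\Omega$. For $0\le s<s'\le\eta$, pair the equation with $\zeta^2u$, where $\zeta$ cuts off between $s$ and $(s+s')/2$. Apply the first inequality of (7) to $\zeta u$. Estimate the commutators by the second inequality, using a cutoff between $(s+s')/2$ and $s'$. With norms taken on $\Omega'$, this gives
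$$\phi(s)^2\le C\Big(\|f\|\,\|u\|+\|u\|^2+(s'-s)^{-3\mu}\phi(s')^{2-1/\mu}\|u\|^{1/\mu}\Big).$$
By Young's inequality,
$$\phi(s)^2\le\tfrac12\phi(s')^2+C(s'-s)^{-6\mu^2}(\|f\|^2+\|u\|^2).$$
The standard iteration lemma [Gi, Ch. V, Lemma 3.1] yields
$$\|U^{1/2}u\|_{L^2(\Omega)}\le C\eta^{-3\mu^2}\big(\|f\|_{L^2(\Omega')}+\|u\|_{L^2(\Omega')}\big).$$

Take $\Omega$ to be a shell at distance comparable to $\eta$ from the boundary. There $U^{1/2}\ge c\,\eta^{-4\mu^2}$, so the estimate gains a factor $\eta^{\mu^2}$. Repeating it on nested shells gives $\|u\|_{L^2(\Omega)}=O(\eta^\infty)$. By (8), $u\in\mathcal S$, with uniform bounds. Coercivity gives uniqueness.

**Pseudolocality.** Let $\zeta_1,\zeta_2$ have disjoint compact supports. By (8), both $\zeta_1\mathcal G\zeta_2$ and its adjoint map $L^2$ to $C^\infty$. So its kernel has all derivatives in either variable in $L^2$, and is smooth. Finally,
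$$(1-\zeta')\mathcal G\zeta=-\mathcal G[\mathcal H,\zeta']\mathcal G\zeta,$$
and $[\mathcal H,\zeta']\mathcal G\zeta$ has a smooth compactly supported kernel. ∎

Let $\chi_\varepsilon$ be a radial cutoff supported in $|v|\le\varepsilon$ and equal to $1$ near $0$. Define
$$Q_w(v,v')=\chi_\varepsilon(v-v')\cdot\big(\text{the }E^-\!\to E^+\text{ block of }\mathsf D_w^{2l-1}\mathcal G_w\big)(v,v').\tag{9}$$
We have
$$\mathsf D\,\mathsf D^{2l-1}\mathcal G=1-U\mathcal G,\qquad \mathsf D^{2l-1}\mathcal G\,\mathsf D=1-U\mathcal G+\mathsf D^{2l-1}\mathcal G[\mathsf D,U]\mathcal G .\tag{10}$$
Since $U=0$ on $\frac12\mathbb B$, pseudolocality shows that $Q_w$ is a two-sided parametrix of $P_w$ on $\frac14\mathbb B$. We use that ball in (2).

### 4.4 Conclusion

**Step 1: Φ is Whitney smooth on $\mathcal K$.** Trivialize $V$ and $E$ locally. At $w_0\in\mathcal K$, the Neumann series
$$\sum_j\big(-\mathcal G_{w_0}(\mathcal H_w-\mathcal H_{w_0})\big)^j\mathcal G_{w_0}$$
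defines a formal Taylor series in $w-w_0$. Its coefficients are pseudolocal, uniformly in $w_0$. Let $\mathcal G^k_{w_0}(w)$ be its truncation at order $k$. Then
$$\mathcal G^k_{w_0}-\mathcal G^k_{w_1}=\mathcal G^k_{w_0}(1-\mathcal H_w\mathcal G^k_{w_1})-(1-\mathcal G^k_{w_0}\mathcal H_w)\mathcal G^k_{w_1}=O\big(|w-w_0|^{k+1}+|w-w_1|^{k+1}\big).$$
This is Whitney's compatibility condition.

By (9) and (10), $\Pi-\Pi_0$ is a Whitney field of smooth kernels on $\mathcal K$. Hence Φ is a Whitney field of forms. The proof of Lemma 1 applies to formal power series in $w-w_0$, so $d\Phi=0$ as a Whitney field.

By Whitney's extension theorem, there is a smooth form $\widetilde\Phi$ on $\mathcal W$ with these Taylor series. On any submanifold contained in $\mathcal K$, it restricts to the form (2) of the restricted family.

**Step 2: the index is the integral over $\Gamma_t$.** Fix $t>0$. Patching finitely many of the $Q_w$ gives a parametrix $Q$ of $t^mP$ on $M$, which we cut off close to the diagonal.

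On $\Gamma_t\cong M$, deform $Q_w$ linearly to $\kappa^*Q$, and deform the linear connection to the resting one. Lemma 1 and Proposition 2 give
$$\int_{\Gamma_t\times\{t\}}\widetilde\Phi=\operatorname{Tr}S^2-\operatorname{Tr}S'^2=\operatorname{ind}P .\tag{11}$$

**Step 3: passage to $t=0$.** Brasselet and Pflaum [BP] prove that the complex of Whitney forms on a subanalytic set resolves the constant sheaf. So the surjection from germs of smooth forms along $\mathcal T_{\mathcal N}$ to Whitney forms is a quasi-isomorphism. This remains true with coefficients in $o(V)$. Hence there is a *closed* smooth form $\Omega$ near $\mathcal T_{\mathcal N}$ in $\mathcal W$ such that $\widetilde\Phi-\Omega$ vanishes to infinite order on $\mathcal T_{\mathcal N}$.

By Lemma 4,
$$\int_{\Gamma_t\times\{t\}}(\widetilde\Phi-\Omega)=O(t^\infty).$$
For small $t$, the cycles $\Gamma_t\times\{t\}$ and $C$ are homologous in the domain of $\Omega$. Therefore
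$$\int_{\Gamma_t\times\{t\}}\Omega=\int_C\Omega=\int_C\Phi .$$
Letting $t\to0$ in (11) proves the formula.

If the vector fields are analytic, $\Gamma$ is a bounded subanalytic $(n+1)$-chain. Its boundary at $t=0$ gives the subanalytic cycle $\lim\Gamma_t$. If the ranks are constant, compose $u\mapsto Y_t(u)(x)$ with the inverse dilation of $TM\cong\operatorname{gr}TM$. The result extends to $t=0$ as a smooth surjection, so $\Gamma$ extends smoothly to $t=0$. In both cases the limit lies in $\mathcal T$ and is homologous to $\Gamma_t$ in the domain of $\Omega$. ∎

## 5. Localization on the singular set

The *homogeneous dimension* at a regular point is the sum of the weights of $\operatorname{gr}T_xM$.

**Corollary.** *Let $P$ be a ∗-maximally hypoelliptic differential operator, and suppose the homogeneous dimension is odd on $M_{\rm reg}$. If the vector fields are analytic, then*
$$\operatorname{ind}P=\int_{C_{\rm sing}}\Phi .$$
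*If the ranks are constant, as on an Engel manifold, then $\operatorname{ind}P=0$.*

*Proof.* Over $M_{\rm reg}$ the limiting plane $V$ is graded. So $\delta_{-1}$ is a parallel isometry of $V$, and its determinant is $-1$. It multiplies both $P_w$ and $Q_w$ by $(-1)^m$, which conjugates $\Pi$ by a constant diagonal matrix. It also reverses the sign of the Berezin integral. Hence $\Phi=-\Phi$ at every point of $M_{\rm reg}$. ∎

The singular term can be nonzero. On the circle, give $\sin x\,\partial_x$ weight $2$ and $\partial_x$ weight $3$, and let
$$P=(\sin x\,D)^3+i\cos x\,D^2,\qquad D=-i\partial_x .$$
Here $\mathfrak g=\mathbb R^2$ and $\Gamma_t=\{(x,[\sin x:t])\}$. So $C_{\rm sing}$ consists of two projective lines, over $x=0$ and $x=\pi$.

On each of them, in an oriented affine coordinate $a$, the model symbol is $\pm\xi^2(a^3\xi+i)$. Its winding number around a large rectangle in the $(a,\xi)$-plane is $1$. By Theorem A and Proposition 3, $\operatorname{ind}P=2$.
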